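\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf e}

\begin{document}

\title[Reverse cascades for non-resonant NLS]{Reverse cascades and the sharp stability time for non-resonant quintic Schr\"odinger equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bernier, Gr\'ebert and Robert proved that, for the quintic NLS on the circle with a random convolution potential, the low actions of all solutions of size $\eps$ are almost conserved for times $\eps^{-c\log\log\eps^{-1}}$. We show that they are not conserved forever, and that this time is optimal up to the constant $c$. For almost every sufficiently smooth potential, every Fourier mode and every small $\eps$, we construct a solution of size $\eps$ in $H^s$ for which this mode starts almost empty and reaches size $\eps^{1+\nu}$ within time $\eps^{-C\log\log\eps^{-1}}$. The mechanism is Arnold diffusion, driven by a resonance of order $\log\log\eps^{-1}$.
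\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Birkhoff normal form gives a lower bound on the time that the actions of a Hamiltonian PDE need in order to move. It does not say whether they ever do. The known transfers of energy for nonlinear Schr\"odinger equations rely on resonances of low order, and a non-resonant potential destroys all those involving a given mode. In this paper we produce a transfer to such a mode, at the time scale where the normal form stops.

\subsection{Main results and comments}
We consider
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu=-\partial_x^2u+V*u+\sigma|u|^4u,\qquad x\in\T=\R/2\pi\Z,\quad\sigma=\pm1 .
\end{equation}
We write $u=\sum u_ke^{ikx}$ and normalize $V$ so that the linear frequencies are $\omega_k=k^2+V_k$. The potential is random:
\begin{equation}\label{random}
V_k=\varsigma_kX_k,\qquad \varsigma_k\asymp\langle k\rangle^{-s_*},
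\end{equation}
where the $X_k$ are independent standard real Gaussian variables.

When $\varsigma_k$ is a constant multiple of $\langle k\rangle^{-s_*}$, Bernier, Gr\'ebert and Robert proved the following \cite[Theorem 1.3 and Proposition 1.4]{BGR}. Almost surely, for $s>2/5$ and $\nu>0$, there is $c>0$ such that every solution with $\eps=\|u(0)\|_{H^s}$ small enough satisfies
\begin{equation}\label{BGR}
\big||u_k(t)|^2-|u_k(0)|^2\big|\le\eps^{6-\nu}\qquad\text{for }k\in\Z,\quad|t|<\eps^{-c\log\frac{\log\eps^{-1}}{\log(2\langle k\rangle)}} .
\end{equation}
They concluded that cascades from high to low modes must be very slow, and left open whether they exist. Our main result is that they do.

\begin{theorem}\label{main}
For all $s\ge0$ and $\nu\in(0,1]$ there is $s_0$ such that, if $s_*\ge s_0$, the following holds almost surely. For all $k\in\Z$, all $K\ge|k|$ and all sufficiently small $\eps>0$, there are a smooth solution $u$ of \eqref{NLS} and a time
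\[
0<T\le\eps^{-3s_*\log\log\eps^{-1}}
\]
such that
\[
\sup_{0\le t\le T}\|u(t)\|_{H^s}\le\eps,\qquad\sum_{|j|\le K}|u_j(0)|^2\le\eps^8,\qquad|u_k(T)|\ge\eps^{1+\nu}.
\]
\end{theorem}

Together with \eqref{BGR}, this determines the stability time of every mode.

\begin{corollary}
Let $s>2/5$, let $s_*$ be large enough in terms of $s$, and let $V$ be as in \eqref{BGR}. Let $T_k(\eps)$ be the infimum of the times $t>0$ at which some solution with $\|u(0)\|_{H^s}\le\eps$ satisfies $||u_k(t)|^2-|u_k(0)|^2|\ge\eps^3$. Then almost surely, for every $k\in\Z$,
\[
\log T_k(\eps)\asymp\log\eps^{-1}\,\log\log\eps^{-1}\qquad\text{as }\eps\to0 .
\]
\end{corollary}

\subsubsection{Comments}
\begin{itemize}
\item The equation is fixed. The potential is typical, it does not depend on $\eps$, and the conclusion holds for all small $\eps$.
\item The solution stays in the ball of radius $\eps$ of $H^s$. Even so, the action of the mode $k$ changes by almost the largest possible amount, which is $\eps^2$.
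\item The $\log\log$ in \eqref{BGR} comes from a small divisor estimate that is doubly exponential in the order. Our resonance shows that this dependence cannot be improved.
\item The threshold $s_0$ is large and we have not optimized it. We do not treat rough or multiplicative potentials, and we make no claim about typical initial data.
\end{itemize}

\subsubsection{Related literature}
Normal forms give stability over arbitrary polynomial times in high regularity \cite{BG06}, and for the low actions in the energy space \cite{BG22} and below it \cite{BGR}. For a class of random convolution potentials, Bourgain \cite{Bou} constructed invariant tori of full dimension for \eqref{NLS}.

On the side of instability, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained large growth of Sobolev norms for the cubic equation on $\T^2$. This was extended to the quintic equation on $\T^2$ in \cite{HP}, and Chen \cite{Chen} recently constructed infinite cascades for the cubic one. Guardia \cite{Gua} allows a convolution potential on $\T^2$, by working at frequencies where it is negligible. On the circle, Gr\'ebert and Thomann \cite{GT} found periodic exchanges among four modes for the resonant quintic equation. Chaotic exchanges for some resonant PDEs are constructed in \cite{GGMP}. To our knowledge, no transfer to a fixed mode was known for small solutions with a typical potential.

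In finite dimension, diffusion goes back to Arnold \cite{Arn}. The examples showing that stability times are nearly optimal \cite{MS,Zha} use perturbations designed for the purpose.

\subsection{Sketch of proof}
Take $k=0$, and let $\delta$ be slightly smaller than $\eps$.

\subsubsection{A long resonance}
We cancel $V_0$ by a sum of other numbers $\pm V_j$, chosen greedily. Each step raises the error to a fixed power larger than one. So $O(\log\log\delta^{-1})$ steps bring it below $\delta^4$, the size of the nonlinear frequency shifts. Five more modes restore the conservation of momentum and of $\sum\pm j^2$.

We then need a lower bound on the corresponding coefficient of the normal form. It is a sum over a very large number of trees. We take the modes with sign $+$ on the positive half-line and those with sign $-$ on the negative one. All the dominant trees then have the same sign.

\subsubsection{Steering its phase}
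A weak resonance alone transfers almost nothing, because the transfer detunes it. We therefore add two resonances of order six. The first is a pendulum, each turn of which shifts the phase of the long resonance by about $\pi/3$. The second splits the separatrices of the pendulum, so that we can choose when it turns. We use this freedom to keep the phase favourable.

The use of three resonances is Chirikov's picture of Arnold diffusion \cite{Chi}. Driving a slow variable by choosing an itinerary in a horseshoe is an idea of Gelfreich and Turaev \cite{GeT}. As in \cite{CKSTT}, unwanted resonances are excluded by a generic choice of the modes; here their order is unbounded.

\section{A Birkhoff normal form in the Wiener algebra}\label{sec:bnf}

Equation \eqref{NLS} reads $i\dot u_k=\partial_{\bar u_k}H$, where
\[
H=H_2+P_6,\qquad H_2=\sum\omega_k|u_k|^2,\qquad P_6=\frac{\sigma}{6\pi}\int_\T|u|^6dx .
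\]
Put $|u|_1=\sum|u_k|$. We consider real polynomials
\[
P=\sum_{k_1+\dots+k_q=l_1+\dots+l_q}P_{\boldsymbol k,\boldsymbol l}\,u_{k_1}\cdots u_{k_q}\bar u_{l_1}\cdots\bar u_{l_q},\qquad\|P\|=\sup|P_{\boldsymbol k,\boldsymbol l}|,
\]
with symmetric coefficients. The \emph{divisor} of a monomial is $\sum\omega_{k_i}-\sum\omega_{l_i}$. The monomial is \emph{$\gamma$-resonant} if its divisor has modulus less than $\gamma$.

In a Poisson bracket the contracted index is fixed by the momentum condition. Hence $\|\{P,Q\}\|\le Cqq'\|P\|\|Q\|$ if $Q$ has degree $2q'$. Put $\bar s=\max(s,3)$, and let $X$ be $\ell^1$ or $H^{s'}$ with $0\le s'\le\bar s$. Young's inequality gives
\begin{equation}\label{tame}
\begin{aligned}
\|\nabla P(u)\|_X&\le Cq^{\bar s+2}\|P\|\,|u|_1^{2q-2}\|u\|_X,\\
\|\mathrm d\nabla P(u)v\|_{L^2}&\le Cq^2\|P\|\,|u|_1^{2q-2}\|v\|_{L^2}.
\end{aligned}
\end{equation}
The next statement is standard. Crude constants are enough for us.

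\begin{proposition}\label{bnf}
Let $R\ge6$, $0<\gamma<1$ and $B=(CR/\gamma)^R$, with $C$ large depending on $\bar s$. On $\{|u|_1<B^{-2}\}$ there is a real analytic symplectic map $\tau$, which commutes with phase rotations and translations and preserves smoothness, such that
\[
H\circ\tau=H_2+Z_6+Z_{10}+Z_{14}+\cdots,\qquad\deg Z_j=j,\quad\|Z_j\|\le B^{j-2}.
\]
For $j\le R$ all the monomials of $Z_j$ are $\gamma$-resonant, and $Z_6$ is the $\gamma$-resonant part of $P_6$. Moreover $\|\tau(u)-u\|_X\le B^5|u|_1^4\|u\|_X$, and the Taylor coefficients of $\tau$ of degree at most $R$ are bounded by $B^{3R}$.
\end{proposition}

\begin{proof}
Suppose that the terms of degree less than $j\le R$ are normalized, and that the term of each degree $l\ge6$ has norm at most $b^{l-2}$. Dividing coefficients by divisors, we find $\chi$ of degree $j$, with $\|\chi\|\le b^{j-2}/\gamma$, whose bracket with $H_2$ cancels the non-resonant part of degree $j$. Compose with the time-one flow of $\chi$ and expand in Lie series. The new term of degree $l$ has norm at most
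\[
\sum_{i\le l-2}\frac{(CRl/\gamma)^i}{i!}\,b^{l-2}\le(C'Rb/\gamma)^{l-2}.
\]
Only degrees congruent to $2$ modulo $4$ occur, so there are at most $R/4$ steps. The bound on $\tau-\mathrm{Id}$ follows from \eqref{tame}. It also holds with $u$ and $\bar u$ as independent complex variables, and Cauchy's estimates give the last claim.
\end{proof}

\section{Small divisor estimates and choice of the modes}\label{sec:modes}

A Galilean transformation replaces $V_j$ by $V_{j+k}$ and preserves \eqref{random}. So we assume from now on that $k=0$. We take $s_*$ large and put
\[
\delta=\eps^{1+\nu/2},\qquad L=\log\log\delta^{-1},\qquad\Gamma=e^{L^8}=\delta^{-o(1)} .
\]
Limits refer to $\delta\to0$. Unless called universal, constants may depend on $V,K,s,s_*$, but never on $\delta$.

For a finitely supported $\ell:\Z\to\Z$ we call $\sum\ell(k)$ its \emph{charge}, and we set
\[
|\ell|=\sum|\ell(k)|,\qquad p(\ell)=\sum k\,\ell(k),\qquad q(\ell)=\sum k^2\ell(k).
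\]
The unit vectors are $\e_k$. The monomial $u^\ell$ contains $u_k^{\ell(k)}$ if $\ell(k)>0$ and $\bar u_k^{-\ell(k)}$ if $\ell(k)<0$. Its $|\ell|$ factors are the \emph{legs} of $\ell$.

\subsection{Properties of the potential}
Let $c_*=1/(2s_*)$ and let $N$ be a large integer. A set $E\subset\Z$ is \emph{$N$-admissible} if $\#E\le\sqrt{\log N}$ and $E\subset[-N^{1-c_*},N^{1-c_*}]$. An integer $k$ with $N\le|k|\le2N$ is \emph{compatible} with $E$ if the following holds. Let $m\ne0$ and $e$ be integers and let $\ell\in\Z^E$, with $|m|,|e|,|\ell|\le\log N$. Put $p=p(\ell)$ and $q=q(\ell)+e$. Then
\begin{equation}\label{compat}
2(mk^2+q)-(mk+p)^2\text{ is a perfect square}\ \Longrightarrow\ (m,q)=(1,p^2)\text{ or }(m,p)=(2,0).
\end{equation}

\begin{lemma}\label{potential}
Almost surely there are $C_V$ and $K_0$ such that:
\begin{enumerate}
\item[(i)] $|V_k|\le C_V\langle k\rangle^{1-s_*}$ for all $k$.
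\item[(ii)] $\operatorname{dist}(\ell\cdot V,\Z)\ge C_V^{-1}\prod_{\ell(k)\ne0}(|\ell(k)|\langle k\rangle)^{-s_*-2}$ for all $\ell\ne0$.
\item[(iii)] Let $N\ge K_0$, let $E$ be $N$-admissible, and let $\mathcal J\subset[-3N^{-s_*},3N^{-s_*}]$ be an interval of length $N^{-s_*-3/4}$. Then each of the two intervals $\pm[N,2N]$ contains an integer $k$ compatible with $E$ such that $V_k\in\mathcal J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from the Borel--Cantelli lemma, as in \cite[Lemma 5.1]{BGR}. For (ii), use $\mathbb P(\operatorname{dist}(\ell\cdot V,\Z)\le x)\le Cx\langle k\rangle^{s_*}$ for any $k$ in the support of $\ell$, and $\sum_\ell\prod_{\ell(k)\neq0}(|\ell(k)|\langle k\rangle)^{-2}<\infty$.

For (iii) we count the integers that violate \eqref{compat}. There are $N^{o(1)}$ choices of $(m,e,\ell)$, and $p^2,|q|\le N^{2-2c_*+o(1)}$. Call the square $y^2$, with $y\ge0$.
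\begin{itemize}
\item If $m\notin\{1,2\}$, the expression is negative.
\item If $m=1$ and $q\ne p^2$, then $(k-p)^2-y^2=2(p^2-q)\ne0$. The integer $|k-p|-y$ is $O(N^{1-c_*})$ and determines $|k-p|$.
\item If $m=2$ and $p\ne0$, then $y^2=-4pk+2q-p^2$. So $y\le N^{1-c_*/2+o(1)}$, and $y$ determines $k$.
\end{itemize}
Thus each interval contains at least $N/2$ compatible integers, and they do not depend on $V$.

Each $V_k$ falls in a given interval as in (iii), with half the length, with probability at least $cN^{-3/4}$. The probability that none does is at most $\exp(-cN^{1/4})$. There are at most $\exp(\log^2N)$ sets $E$, and $O(N)$ such intervals suffice for every $\mathcal J$ to contain one. The Borel--Cantelli lemma concludes the proof.
\end{proof}

We fix such a potential. We enlarge $K_0$ so that $K_0>2K$ and $K_0^2\ge10(1+\sup|V_k|)$.

\subsection{The small modes}
By (iii) we can choose $k_+\ge K_0$ and $k_-\le-K_0$ such that $V_0V_{k_+}<0<V_0V_{k_-}$, with $|V_{k_\pm}|$ as small as we like. For a suitable even integer $m_0\geq 2$, the number
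\[
\rho_1=V_0+m_0(V_{k_+}-V_{k_-})
\]
is then as small as we like. It is nonzero by (ii).

Given $\rho_j$, let $K_j=\lceil|\rho_j|^{-1/s_*}\rceil$. Using (iii), choose $k_j\in(-1)^{j+1}[K_j,2K_j]$ such that
\[
\rho_{j+1}:=\rho_j+(-1)^{j+1}V_{k_j}\in\big[K_j^{-s_*-3/4},\,2K_j^{-s_*-3/4}\big].
\]
We take $k_j$ compatible with $\{0,k_\pm,k_1,\dots,k_{j-1}\}$ whenever this set is $K_j$-admissible. This is the case for all large $j$, because
\[
\log K_{j+1}=\vartheta\log K_j+O(1),\qquad\vartheta=1+\frac3{4s_*}.
\]

So far nothing depends on $\delta$. Let $n$ be the least multiple of $4$ with $|\rho_{n+1}|\le\delta^4$, and set
\[
\alpha=\e_0+m_0(\e_{k_+}-\e_{k_-})+\sum_{j\le n}(-1)^{j+1}\e_{k_j},\qquad r=|\alpha|+5,\qquad R=10r .
\]
Then $\alpha$ has charge $1$, $|\alpha|\equiv1\pmod4$ and $|\alpha\cdot V|\le\delta^4$. Also $\sum|\alpha(k)V_k|\le2|V_0|+1$. The following property will be used several times:
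\begin{equation}\label{sides}
\text{each leg of $\alpha$, at a mode $k$, contributes $|k|$ to $p(\alpha)$; exactly one leg has $k=0$.}
\end{equation}

The support $S^\flat$ of $\alpha$ is the set of \emph{small modes}. From now on $N$ denotes their largest modulus. We have $n=L/\log\vartheta+O(1)$ and $K_n\le C\delta^{-4\vartheta^3/s_*}$. Summing a geometric series gives
\[
\sum_{i\le n/4}2\log K_{4i}\le\frac{8\vartheta^3}{s_*(1-\vartheta^{-4})}\log\delta^{-1}+O(n).
\]
The fraction tends to $8/3$ as $s_*\to\infty$. Hence, for large $s_*$,
\begin{equation}\label{sizes}
r\to\infty,\qquad r\le\tfrac32s_*L,\qquad\delta^{-1/s_*}\le N\le\delta^{-5/s_*},\qquad\prod_{i\le n/4}K_{4i}^2\le\delta^{-2.8}.
\end{equation}
The modes $0$, $k_\pm$ and those $k_j$ with $\log K_j<L^3$ are called \emph{low}.

\subsection{The large modes}
For $i=2,0,1$, in this order, we choose five integers $h_{i1},\dots,h_{i5}$ such that
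\begin{equation}\label{six}
\begin{aligned}
b_i+h_{i1}+h_{i2}&=h_{i3}+h_{i4}+h_{i5},\\
b_i^2+h_{i1}^2+h_{i2}^2&=h_{i3}^2+h_{i4}^2+h_{i5}^2+2d_i .
\end{aligned}
\end{equation}
Here $b_2=p(\alpha)$, $b_0=h_{21}$, $b_1=h_{01}$, $2d_2=p(\alpha)^2-q(\alpha)$ and $d_0=d_1=0$. Note that $d_2$ is an integer. In the $i$-th sextuple we call $b_i,h_{i1},h_{i2}$ \emph{incoming} and the others \emph{outgoing}. The fifteen $h_{ij}$ form the set $S^\sharp$ of \emph{large modes}, and $S=S^\flat\cup S^\sharp$.

With $\mathbf h_i=\e_{h_{i1}}+\e_{h_{i2}}-\e_{h_{i3}}-\e_{h_{i4}}-\e_{h_{i5}}$, define
\[
\ell_0=\e_{b_0}+\mathbf h_0,\qquad\ell_1=\e_{b_1}+\mathbf h_1,\qquad\ell_2=\alpha+\mathbf h_2,\qquad\Lambda=\Z\ell_0+\Z\ell_1+\Z\ell_2 .
\]
The charge, $p$ and $q$ vanish on $\Lambda$. The vector $\ell_2$ is the long resonance, and $|\ell_2|=r$.

\begin{lemma}\label{large}
The large modes can be chosen so that they and their mutual differences have modulus between $N^{24}$ and $N^{C_1}$, with $C_1$ universal, and so that the following holds. Let $\ell\in\Z^S$ and $e\in\Z$, with $|\ell|\le R$ and $|e|\le N^{10}$. Suppose that $2(q(\ell)+e)-p(\ell)^2$ is a perfect square. Then
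\[
\ell=\ell^\sharp+\ell^\flat+j_0\ell_0+j_1\ell_1+j_2\ell_2,\qquad|j_i|\le R,\quad\ell^\flat\in\Z^{S^\flat},
\]
where $\ell^\sharp$ is $0$, $\e_X$ or $\e_X+\e_{X'}$, with $X,X'\in S^\sharp$. In the last case $p(\ell^\flat)=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: parametrization.} The solutions of \eqref{six} are
\[
(h_{ij}-b_i)_{j\le5}=(x_1+x_2+x_4,\ x_2-x_3,\ x_2+x_4,\ -x_3,\ x_1+x_2),\qquad x_1x_4-x_2x_3=d_i
\]
(compare \cite[Section 2]{Kis}). With three new variables for each $i$, take
\[
(x_1,x_2,x_3,x_4)=(1+t_1t_2,\ t_3+t_1t_2t_3+d_it_1,\ t_2,\ t_2t_3+d_i).
\]
For real $t$ this gives every solution with $x_3\ne0$, so the image is dense in the set of real solutions. The $h_{ij}$ and their differences are non-constant polynomials in nine variables, of degree at most one in each.

Apply Lemma \ref{squares}, with $\mathcal N=N^{12}$, to these polynomials and to all the polynomials $\Delta=2(q(\ell)+e)-p(\ell)^2$. This gives the size bounds. It also shows that if the value of $\Delta$ is a square, then $\Delta\ge0$ on all real solutions of \eqref{six}.

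\emph{Step 2: degenerate real solutions.} A \emph{pattern} $\chi$ assigns $0$ or $1$ to each large mode, and $0$ to $b_2$, so that each sextuple has as many incoming as outgoing ones. We claim that for large real $|\xi|$ there is a real solution $h=\xi\chi+O(1)$.

For $i=0,1$, put the new incoming modes at $\xi\chi$ and let the outgoing triple be a permutation of the incoming one. For $i=2$, let $j\le2$ be the number of incoming ones. If $j=0$, take any fixed solution. Otherwise put the incoming modes at $b_2+\xi\chi$, the outgoing zeros at $b_2+j\eta$ and the outgoing ones at $b_2+\xi-(3-j)\eta$. Then \eqref{six} reduces to $j(3-j)(2\xi\eta-3\eta^2)=2d_2$, which has a solution $\eta=O(1/|\xi|)$.

\emph{Step 3: conclusion.} Subtract from $\ell$ multiples of the $\ell_i$ so that, in each sextuple, its minimum over the three outgoing modes is $0$. Let $o_i$ be a mode where this minimum is attained. Write the resulting vector as $\ell^\sharp+\ell^\flat$.

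Along the solution of Step 2 we have $\Delta=(2m-m^2)\xi^2+O(|\xi|)$, where $m=\ell^\sharp\cdot\chi$. Hence $0\le\ell^\sharp\cdot\chi\le2$ for every pattern.

Take the pattern equal to $1$ at $h_{ij}$ (with $j\le2$) and at $o_i$, and also at $o_{i'}$ if $h_{ij}=b_{i'}$. It shows that $\ell^\sharp(h_{ij})\ge0$. So $\ell^\sharp\ge0$. The pattern equal to $1$ everywhere except at $b_2$ and $o_2$ now gives $|\ell^\sharp|\le2$. If $|\ell^\sharp|=2$, this last pattern gives $\Delta=-4p(\ell^\flat)\xi+O(1)$, so $p(\ell^\flat)=0$.
\end{proof}

By Lemma \ref{potential}(i) and \eqref{sizes},
\begin{equation}\label{tiny}
|\omega\cdot\ell_i|\le2\delta^4,\qquad i=0,1,2 .
\end{equation}

We will use Lemma \ref{large} in the following form. Suppose that
\begin{equation}\label{ab}
p(\ell)=a_1+a_2,\qquad q(\ell)+e=a_1^2+a_2^2,\qquad a_1,a_2\in\Z .
\end{equation}
Then $\Delta=(a_1-a_2)^2$ and the lemma applies. Put $p=p(\ell^\flat)$ and $q=q(\ell^\flat)+e$, so that $p^2,|q|\le N^{11}$. If $\ell^\sharp=\e_X$, then $\Delta=(X-p)^2+2(q-p^2)$, and the size of $X$ forces $q=p^2$. If $\ell^\sharp=\e_X+\e_{X'}$, then $\Delta=(X-X')^2+2q$, which forces $q=0$ when $X\ne X'$. So there are three possibilities when $\ell^\sharp\ne0$:
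\begin{equation}\label{cases}
\begin{array}{lll}
\text{(a)}&\ell^\sharp=\e_X,&\{a_1,a_2\}=\{X,p\};\\
\text{(b)}&\ell^\sharp=\e_X+\e_{X'},\ X\ne X',&\{a_1,a_2\}=\{X,X'\};\\
\text{(c)}&\ell^\sharp=2\e_X,\ p=0,&\{a_1,a_2\}=\{X+d,X-d\},\quad|d|\le|X|/2 .
\end{array}
\end{equation}

\subsection{The resonant monomials}
Put $\gamma=e^{-L^5}$. A factor $u_a$ or $\bar u_a$ with $a\notin S$ is called \emph{external}.

\begin{proposition}\label{classification}
Consider a $\gamma$-resonant monomial of degree at most $R$ with at most two external factors. Either it is $u^\ell$ times a product of actions $|u_k|^2$, $k\in S$, with $\ell\in\Lambda$; or its external part is $u_a\bar u_b$.
\end{proposition}

\begin{proof}
Suppose not. After conjugation, the external part is a product of $j\le2$ factors $\bar u_{a_i}$. Set $a_i=0$ for $i>j$. Up to actions, the rest of the monomial is $u^\ell$ with $\ell\in\Z^S$, and $\ell\notin\Lambda$ if $j=0$. Since $V$ is bounded, \eqref{ab} holds with $|e|\le L^2$. We replace $\ell$ by $\ell^\sharp+\ell^\flat$. Then $|\ell|\le L^3$, and by \eqref{tiny} the divisor changes by $O(R\delta^4)$.

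If $\ell^\sharp\ne0$, we are in one of the cases \eqref{cases}. Suppose that $\ell^\sharp=0$ but that $\ell$ is not supported on the low modes. Let $X=k_i$ be the last mode in its support. By compatibility, (a) or (c) holds for this $X$, with $\ell^\flat$ replaced by the part of $\ell$ on the earlier modes.

In cases (a) and (b), one of the $a_i$ equals $X\in S\setminus\{0\}$, which is impossible. Two situations remain.

\emph{The vector $\ell$ is supported on the low modes.} Then $|a_i|\le e^{2L^3}$. The vector $\ell-\sum_{i\le j}\e_{a_i}$ is nonzero and has $O(L)$ nonzero entries. By Lemma \ref{potential}(ii), its divisor is at least $\gamma_0:=e^{-CL^4}$ in modulus.

\emph{Case (c).} Then $j=2$, $d\ne0$ and $\ell=2\e_X+\ell'$ with $p(\ell')=0$. The vector $\ell'$ is supported on the low modes, since otherwise its last mode would dominate $p(\ell')$. The divisor is
\[
\omega\cdot\ell'-2d^2+(2V_X-V_{X+d}-V_{X-d}),
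\]
and the bracket is $O(|X|^{-2})$. If $\ell'=0$, its modulus is at least $1$. If $\ell'\ne0$ and $|X|\ge\gamma_0^{-1}$, it is at least $\gamma_0/2$, by Lemma \ref{potential}(ii) applied to $\ell'$. If $|X|<\gamma_0^{-1}$, it is at least $\gamma_0^C$, by the same estimate applied to the whole vector.

All these bounds are much larger than $\gamma+R\delta^4$, a contradiction.
\end{proof}

\section{The coefficient of the long resonance}

We apply Proposition \ref{bnf} with these values of $R$ and $\gamma$. Note that $B^{3R}\le\Gamma$.

\begin{proposition}\label{coefficient}
The coefficient $\mathfrak c$ of $u^{\ell_2}$ in $Z_r$ satisfies $|\mathfrak c|\ge\delta^3$.
\end{proposition}

\begin{proof}
\emph{Step 1: tree expansion.} Let $\mathcal A$ be the set of legs of $\alpha$. Let $\mathcal B$ be the set of legs of $\ell_2$ other than the one at $h_{25}$. We regard $u$ and $\bar u$ as independent. We attach a variable to each leg of $\mathcal B$, substitute for $u_k$ or $\bar u_k$ the sum of the variables of the corresponding legs, and set all other coordinates to zero.

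Let $A\subset\mathcal B$ have charge $\pm1$; we identify $A$ with its vector. Let $\tau_A$ be the coefficient of the product of the variables of $A$ in the component $\pm p(A)$ of $\tau$ (sign $+$) or of $\bar\tau$ (sign $-$). Put
\[
D(A)=\omega_{\pm p(A)}\mp\omega\cdot A .
\]
For a single leg, $\tau_A=1$.

Write the equation of $H\circ\tau$ as $i\dot v=\omega v+G(v)$, and define $G_A$ in the same way. We claim that $G_A=0$ for $A\ne\mathcal B$. Indeed, if $G_A\ne0$, then $|A|\ge5$, and $A\mp\e_{\pm p(A)}\in\Lambda$ by Proposition \ref{classification}. This vector is nonzero. It has at most one nonzero entry on the outgoing modes of $\ell_0$ and $\ell_1$, so it is a multiple of $\ell_2$. Therefore $A=\mathcal B$.

The map $\tau$ conjugates the two equations. Comparing coefficients in this identity, and using the claim, we obtain
\begin{equation}\label{recursion}
D(A)\tau_A+12\sigma\sum\tau_{A_1}\cdots\tau_{A_5}=G_A\qquad(|A|\ge5).
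\end{equation}
The sum is over the unordered partitions of $A$ into five sets of charge $\pm1$.

Thus, for $A\ne\mathcal B$, the number $\tau_A$ is a sum over the trees obtained by repeated partitions of $A$. The weight of a tree is the product of $-12\sigma/D(A')$ over its vertices $A'$ with $|A'|\ge5$. There are at most $r^{Cr}\le\Gamma$ trees.

For $A=\mathcal B$, the number $G_{\mathcal B}$ is $\mathfrak c$ times a product of factorials of multiplicities, which does not depend on $\delta$. Moreover $|D(\mathcal B)\tau_{\mathcal B}|\le C\delta^4\Gamma$ by \eqref{tiny}.

\emph{Step 2: positivity.} Let $A\subset\mathcal A$ have charge $\pm1$ and $|A|\ge5$. By \eqref{sides}, $p(A)^2$ is at least the sum of $k^2$ over all the legs of $A$. At least two legs have the sign opposite to the charge, and one of them has $|k|\ge K_0$. Hence $p(A)^2\mp q(A)\ge K_0^2$. The potential contributes at most $3\sup|V_k|+1$ to $D(A)$, so
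\[
1\le D(A)\le N^3 .
\]
All the trees for $\mathcal A$ have the same number of vertices. Their weights therefore have the same sign, and $|\tau_{\mathcal A}|$ is at least the modulus of each.

Choose a tree that first merges the legs of $\e_0+m_0(\e_{k_+}-\e_{k_-})$, and then adds $k_1,k_2,\dots$ four at a time. The divisor at the $i$-th addition is at most $CK_{4i}^2$. By \eqref{sizes},
\[
|\tau_{\mathcal A}|\ge\delta^{2.9}.
\]

\emph{Step 3: the other divisors are large.} Call $A\subsetneq\mathcal B$ \emph{mixed} if it has charge $\pm1$, has at least five legs, and contains a large mode. We claim that then $|D(A)|\ge N^9$.

Otherwise \eqref{ab} holds for $\ell=\pm A$, with $a_1=p(\ell)$, $a_2=0$ and $|e|\le N^{10}$. Since $a_2=0$, \eqref{cases} shows that either $\ell^\sharp=0$, or $\ell^\sharp=\e_X$ and $p(\ell^\flat)=0$. Looking at the outgoing modes of $\ell_0$ and $\ell_1$ gives $j_0=j_1=0$. Looking at $h_{25}$ gives $j_2=\ell^\sharp(h_{25})$.

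If $j_2=0$, then $A$ has exactly one large leg, and its other legs, at least four, have total momentum zero. If $j_2=1$, then $\ell=A$, and $\mathcal B\setminus A$ is a nonempty subset of $\mathcal A$ with charge and momentum zero. Both contradict \eqref{sides}.

\emph{Step 4: the dominant term.} Expand the sum in \eqref{recursion}, for $A=\mathcal B$, into trees. Those with no mixed vertex split $\mathcal B$ into $\mathcal A$ and four single legs. They add up to $\tau_{\mathcal A}$.

A tree with $m\ge1$ mixed vertices has $4m+1$ maximal subtrees made of legs of $\mathcal A$. Their charges are $\pm1$ and add up to $1$. So they can be merged into a tree for $\mathcal A$ by adding $m$ vertices. By Steps 2 and 3, the weight of the original tree is at most $(N^3/N^9)^m|\tau_{\mathcal A}|$ in modulus. Hence
\[
G_{\mathcal B}=12\sigma\tau_{\mathcal A}\big(1+O(\Gamma N^{-6})\big)+O(\delta^4\Gamma),
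\]
and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{A model system}
Consider the Hamiltonian
\[
\mathcal H=3y_0^2+y_0y_1+3y_1^2+\nu_1y_1-\cos\phi_0-\mu\cos\phi_1 ,
\]
together with a third angle $\phi_2$. The equations are
\begin{equation}\label{model}
\begin{aligned}
\phi_0'&=6y_0+y_1,&\qquad y_0'&=-\sin\phi_0,\\
\phi_1'&=\nu_1+y_0+6y_1,&y_1'&=-\mu\sin\phi_1,\\
\phi_2'&=\nu_2+y_0 .
\end{aligned}
\end{equation}
Let $\nu_1\ge2$ and let $\mu$ be small. We work on the level $\mathcal H=1$, near the separatrix $\{y_1=0,\ 3y_0^2=1+\cos\phi_0\}$. There $\phi_1'\ge1$. We eliminate $y_1$ and use $\psi=\phi_1$ as time. With $z=(\phi_0,y_0)\in\T\times\R$, this gives a system
\[
\frac{dz}{d\psi}=f(z,\psi),\qquad\frac{d\phi_2}{d\psi}=g(z,\psi),
\]
which is $2\pi$-periodic in $\psi$.

\begin{lemma}\label{melnikov}
There are universal constants $\nu_1\ge2$, $\nu_2\in\R$ and $\mu\in(0,1)$ such that the equation for $z$ has a hyperbolic $2\pi$-periodic solution $z_*$ with a transverse homoclinic solution $z_h$, and
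\[
\int_0^{2\pi}g(z_*,\psi)\,d\psi=0,\qquad|g(z_*,\psi)|\le10^{-3},\qquad\Theta:=\int_\R\big(g(z_h,\psi)-g(z_*,\psi)\big)d\psi\in(1,1.1).
\]
\end{lemma}

\begin{proof}
We use the Poincar\'e--Melnikov theorem \cite[Section 4.5]{GH}. It concerns time-periodic Hamiltonians $\mathcal K_0(z)+\mu\mathcal K_1(z,\psi)+O(\mu^2)$ with one degree of freedom, where $\mathcal K_0$ has a saddle $\bar z$ with a homoclinic solution $z^0$. Suppose that
\[
\psi_0\mapsto\int_\R\big(\mathcal K_1(z^0(\psi-\psi_0),\psi)-\mathcal K_1(\bar z,\psi)\big)d\psi
\]
has a nondegenerate critical point. Then for small $\mu\neq0$ the saddle continues to a hyperbolic periodic solution with a transverse homoclinic solution. Both are $O(\mu)$-close to unperturbed ones, and their difference decays exponentially, uniformly in $\mu$.

Here the reduced Hamiltonian is $-y_1$, the saddle is $(\pi,0)$, and we take the branch $y_0>0$ of the separatrix. On it $\mathcal K_1=-\cos\psi/(\nu_1+y_0)$. In the original time $t$ of \eqref{model}, we have $d\psi=(\nu_1+y_0)dt$ and $\psi=\psi_0+\nu_1t+\phi_0(t)/6$, up to a shift of $\psi_0$. The function above is therefore
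\[
\frac1{\nu_1}\operatorname{Re}\Big(e^{i\psi_0}\int_\R y_0(t)\,e^{i\phi_0(t)/6}\,e^{i\nu_1t}\,dt\Big).
\]
The integral is the Fourier transform of a nonzero function with exponential decay. It is analytic in $\nu_1$, so it is nonzero for some $\nu_1\ge2$, and the theorem applies.

Let $-\nu_2=O(\mu)$ be the average of $y_0$ along $z_*$ in the time $t$. The first two conditions then hold for small $\mu$. By dominated convergence, $\Theta\to\int y_0\,dt=\pi/3$ as $\mu\to0$.
\end{proof}

\subsection{Reduction to the model}
Let $v$ solve the equation of $H\circ\tau$. Write $v_k=\sqrt{I_k}\,e^{-i\theta_k}$ for $k\in S$, let $w$ be the part of $v$ outside $S$, and put $\phi_i=\ell_i\cdot\theta$. By Proposition \ref{classification},
\[
H\circ\tau=H_2+Z^{(0)}(I,\phi_0,\phi_1,\phi_2)+Z^{(2)}+Z^{(\ge3)}+\sum_{j>R}Z_j .
\]
The superscript is the degree in $w$, and $Z^{(2)}$ is a Hermitian form in $w$.

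With $M=\sum_SI_k$, counting the monomials of $P_6$ gives
\begin{equation}\label{Z0}
Z^{(0)}=\sigma\Big(2M^3-3M\sum I_k^2+\frac43\sum I_k^3\Big)+24\sigma\sum_{i=0,1}|v^{\ell_i}|\cos\phi_i+Z'+2\operatorname{Re}(\mathfrak c\,v^{\ell_2})+Z''.
\end{equation}
Here $Z'$ collects the terms of degree at least $10$ that do not depend on $\phi_2$; it is a polynomial in $I_0$. The remaining terms $Z''$ depend on $\phi_2$ and contain $v_0$ or $\bar v_0$. Their degree exceeds $r$, so it is at least $r+4$.

Let $I^\circ_k=\delta^2$ for all $k\in S$, with four exceptions:
\[
I^\circ_0=\delta^{10},\qquad I^\circ_{h_{22}}=2\delta^2,\qquad I^\circ_{h_{12}}=I^\circ_{h_{13}}=\mu\delta^2 .
\]
Then $\ell_0\cdot I^\circ=\ell_1\cdot I^\circ=0$ and $\ell_2\cdot I^\circ=\delta^{10}$. Put $M^\circ=\sum I_k^\circ$ and
\[
\kappa=(\#S)^{-1/2}\to0,\qquad a=\frac{2\delta^3}{\sqrt{M^\circ}}\asymp\kappa\delta^2,\qquad\lambda=6M^\circ a=\frac{24\delta^6}{a}\asymp\frac{\delta^4}{\kappa}.
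\]
We define $y_0,y_1,y_2$ and $Y^\perp\perp\Lambda$ by
\[
I=I^\circ-\sigma aY,\qquad Y=\nu_1\e_{h_{11}}+\nu_2\e_{h_{22}}+y_0\ell_0+y_1\ell_1+y_2\ell_2+Y^\perp,
\]
and we set $E=\mathcal H-1$.

We take $s_*$ so large that $N^{C_1\bar s}\le\delta^{-\nu/100}$. We consider solutions starting with $w=0$, $Y^\perp=0$ and $y_2=E=0$, as long as
\begin{equation}\label{region}
t\le\delta^{-r-2},\quad(z,y_1)\text{ is near the separatrix},\quad|y_2|\le\kappa^4,\quad I_0\ge\delta^{10}/2 .
\end{equation}

\begin{lemma}\label{apriori}
As long as \eqref{region} holds, the solution exists, $\|w\|_{H^{\bar s}}+|Y^\perp|\le\delta^{4r}$ and $|E|\le C\kappa$. Moreover
\begin{equation}\label{drift}
\frac d{dt}\sqrt{I_0}=\sqrt2\,|\mathfrak c|\,\delta^{r-1}\big(\sin(\phi_2-\arg\mathfrak c)+o(1)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $N_*=N^{3C_1}$. If a monomial of $Z^{(2)}$ contains $w_k\bar w_l$ with $k\ne l$, then $|k-l|$ and $|k^2-l^2|$ are $O(RN^{2C_1})$. So $|k|,|l|\le N_*$. Hence $H_2+Z^{(0)}+Z^{(2)}$ commutes with
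\[
W^2=\sum_{k\notin S}\max(N_*,|k|)^{2\bar s}|w_k|^2 .
\]
While $W+|Y^\perp|\le\delta^{4r}$, \eqref{tame} gives $|\dot W|\le\delta^{-C}W^2+\delta^{9r}$. The same bound holds for $|\dot Y^\perp|$, because $Z^{(0)}$ moves $I$ only within the span of $\Lambda$. Integrating up to time $\delta^{-r-2}$ gives $W+|Y^\perp|\le\delta^{6r}$. This closes the bootstrap, and the bound in $H^{\bar s}$ lets us continue the solution.

In the same way, $\sum_S\omega_kI_k+Z^{(0)}$ varies by at most $\delta^{6r}$. We have
\[
\ell_0\cdot\ell_0=\ell_1\cdot\ell_1=6,\quad\ell_0\cdot\ell_1=\ell_0\cdot\ell_2=1,\quad\ell_1\cdot\ell_2=0,\quad\ell_2\cdot\ell_2=O(\kappa^{-2}).
\]
Expanding \eqref{Z0} and using \eqref{tiny}, we find that this quantity is a constant minus $24\sigma\delta^6(\mathcal H+O(\kappa))$. This bounds $E$.

Finally, $\dot I_0=-\partial_{\theta_0}(H\circ\tau)$ and $|v^{\ell_2}|=\sqrt{2I_0}\,\delta^{r-1}(1+o(1))$. The contribution of $Z''$ to $\dot I_0$ is at most $\Gamma^2\delta^{r+3}\sqrt{I_0}$. That of $w$ and of the terms of degree above $R$ is at most $\delta^{7r}$. Since $|\mathfrak c|\ge\delta^3$, we obtain \eqref{drift}.
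\end{proof}

We gather the remaining variables, with weights, in
\[
\zeta=\big(\kappa^{-1/2}E,\ \kappa^{-4}y_2,\ \delta^{-100}Y^\perp,\ \delta^{100}\theta,\ w\big).
\]
Here $\theta$ is lifted to $\R^S$, and $\|\zeta\|$ is the sum of the Euclidean and $L^2$ norms of the components. The difference between two solutions at the same value of $\psi=\phi_1$ is denoted by $[\,\cdot\,]$.

\begin{lemma}\label{reduced}
As long as \eqref{region} holds,
\[
\frac{dz}{d\psi}=f(z,\psi)+o(1),\qquad\frac{d\phi_2}{d\psi}=g(z,\psi)+o(1),
\]
and the error terms have Lipschitz constants $o(1)$ with respect to $(z,\phi_2,\zeta)$. For two solutions,
\[
\frac d{d\psi}\|[\zeta]\|\le o(1)\big(|[z]|+|[\phi_2]|+\|[\zeta]\|\big).
\]
\end{lemma}

\begin{proof}
We first work in the time $\lambda t$. The first term of \eqref{Z0} contributes to $\phi_i'$ the amount
\[
\frac\sigma\lambda\Big(-6M\,\ell_i\cdot I+4\sum\ell_i(k)I_k^2\Big)=\ell_i\cdot Y+O(\kappa).
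\]
The second contributes $O(\kappa)$ to $\phi_i'$, $-\sin\phi_0+O(\kappa)$ to $y_0'$, and $-\mu\sin\phi_1+O(\kappa)$ to $y_1'$. The contributions of $H_2$ and $Z'$ are $O(\kappa)$, by \eqref{tiny} and Proposition \ref{bnf}. So we obtain \eqref{model}, up to errors that are $O(\kappa)$ together with their derivatives in $y_0,y_1,\phi_0,\phi_1$ and $\kappa^{-4}y_2$. Since \eqref{model} conserves $\mathcal H$, the same bound holds for $E'$.

The terms considered so far do not move $y_2$ or $Y^\perp$. Their derivatives in $Y^\perp$, and all first derivatives of their contributions to $\theta'$, are $O(\delta^{-50})$. This explains the weights in $\zeta$.

All other contributions to the equations for $(I,\theta)$ have degree at least $r-2$ or contain $w$. By \eqref{tame} and Lemma \ref{apriori}, they and their Lipschitz constants are $O(\delta^{r-C})$, which is smaller than any fixed power of $\delta$.

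We now express $y_1$ through $(z,\psi,E)$ and divide by $\phi_1'\asymp1$. This proves all the claims except the one for $[w]$.

The equation for $w$ is $dw/d\psi=-i(\lambda\phi_1')^{-1}(\omega+\mathcal Q)w+\cdots$. Here $\mathcal Q$ is the self-adjoint operator associated with $Z^{(2)}$, and the omitted terms have Lipschitz constant $O(\delta^r)$. In the equation for $[w]$, the self-adjoint part does not change $\|[w]\|_{L^2}$. The difference of the coefficients multiplies $\omega w$ or $w$, whose $L^2$ norms are $O(\delta^{4r})$. This gives the last claim.
\end{proof}

\subsection{Choosing the itinerary}
Let $F$ be the period map of $dz/d\psi=f(z,\psi)$. The set
\[
\mathcal X=\{z_*(0)\}\cup\{z_h(2\pi j):j\in\Z\}
\]
is compact, and it is hyperbolic for $F$ because $z_h$ is transverse \cite{Pal}. Take an adapted metric \cite[Section 6.4]{KH}. Unit unstable and stable vectors then give affine coordinates $(x^u,x^s)$ centred at each point of $\mathcal X$.

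Let $\eta>0$ be small, independent of $\delta$. A \emph{step} is a pair $P,P'\in\mathcal X$ with $|F(P)-P'|\le\eta^2$. Since the splitting is continuous, in the coordinates at $P$ and $P'$ and on the box $|x^u|,|x^s|\le\eta$ we have
\[
F(x^u,x^s)=(\beta^ux^u,\beta^sx^s)+\mathcal E,\qquad|\beta^u|\ge\beta,\quad|\beta^s|\le\beta^{-1},\quad|\mathcal E|\le\eta'\eta,\quad\operatorname{Lip}\mathcal E\le\eta'.
\]
Here $\beta>1$ is fixed and $\eta'\to0$ as $\eta\to0$.

A family of our solutions is an \emph{unstable curve at $P$}, at a time $\psi\in2\pi\Z$, if at that time it is parametrized by $x^u\in[-\eta,\eta]$ and
\[
|x^s|\le\eta,\qquad|[x^s]|\le|[x^u]|,\qquad\|[\zeta]\|\le|[x^u]|,\qquad|[\phi_2]|\le C_2|[x^u]| .
\]

\begin{lemma}\label{graph}
There is $C_2$ such that the following holds for small $\eta$ and then small $\delta$. For every step $(P,P')$, an unstable curve at $P$ contains a subfamily that is an unstable curve at $P'$ one period later, provided the conditions on $t$, $y_2$ and $I_0$ in \eqref{region} hold during that period.
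\end{lemma}

\begin{proof}
By Lemma \ref{reduced}, the bound on $E$ and Gr\"onwall's inequality, $(z,y_1)$ stays near the separatrix during the period. Moreover the new value of $z$ is $F(z)$, up to an error whose size and Lipschitz constant are $o(1)$.

Take two solutions of the curve with $|[x^u]|=d$. After one period,
\begin{gather*}
|[x^u]|\ge(\beta-C\eta'-o(1))d,\qquad|[x^s]|\le(\beta^{-1}+C\eta'+o(1))d,\\
\|[\zeta]\|\le(1+o(1))d,\qquad|[\phi_2]|\le(C_2+C)d,
\end{gather*}
where $C$ depends only on the model. Choose $C_2$ with $C_2+C\le C_2(1+\beta)/2$. Then the three slope conditions are preserved.

The new $x^u$ is a continuous injective function of the old one, and its range contains $[-\eta,\eta]$. The new $|x^s|$ is at most $(\beta^{-1}+\eta')\eta+o(1)\le\eta$.
\end{proof}

We start from the unstable curve at $z_*(0)$ given by
\[
t=\psi=0,\qquad x^s=\phi_2=E=y_2=0,\qquad Y^\perp=0,\qquad w=0 .
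\]
All the angles vanish except $\theta_{h_{03}}=-\phi_0$.

Choose $J=O(\log\eta^{-1})$ such that $|z_h(2\pi j)-z_*(0)|\le\eta^2$ for $|j|\ge J$. Two moves are available at $z_*(0)$.
\begin{itemize}
\item \emph{Waiting} is the step from $z_*(0)$ to itself. It changes $\phi_2$ by $O(\eta)$.
\item A \emph{turn} goes to $z_h(-2\pi J)$, follows $z_h$ and returns to $z_*(0)$, in $2J+1$ steps. It changes $\phi_2$ by $\Theta+O(\eta J)$.
\end{itemize}
These estimates follow from Lemmas \ref{melnikov} and \ref{reduced}. They hold for every solution that is retained. On an unstable curve, $\phi_2$ varies by at most $2C_2\eta$.

Since $1<\Theta<1.1$, at most seven turns bring $\phi_2$ within $0.6$ of $\arg\mathfrak c+\pi/2$ modulo $2\pi$, on the whole curve. We then wait for $C_3J$ periods. We call this a \emph{cycle}.

Since $\eta J\to0$ as $\eta\to0$, for any given $C_3$ we can fix $\eta$ so small that $\sin(\phi_2-\arg\mathfrak c)\ge1/2$ throughout the wait. Each period lasts a time comparable to $\lambda^{-1}$. So if $C_3$ is large, the gain in \eqref{drift} during the wait exceeds twice the possible loss during the turns.

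Put $\iota=|\mathfrak c|\delta^{r-1}/\lambda$, which is smaller than any fixed power of $\delta$. We have shown that a cycle lasts a time $O(\lambda^{-1})$, that $\sqrt{I_0}$ varies by $O(\iota)$ during it, and that at its end $\sqrt{I_0}$ has increased by at least $c\iota$.

\subsection{Conclusion}
We repeat cycles until some solution of the current curve has $I_0\ge a\kappa^4/2$. Until then, including during the last cycle,
\[
\delta^{10}/2<I_0<3a\kappa^4/4 .
\]
Since $I_0=\delta^{10}-\sigma a(y_2+Y^\perp(0))$, we also have $|y_2|<\kappa^4$. By Proposition \ref{coefficient}, the total time is at most
\[
\frac{C\delta}{\iota\lambda}\le C\delta^{-r-1}.
\]
So \eqref{region} holds throughout, and the procedure ends at a time $T<\delta^{-r-2}$. By \eqref{sizes} and $\delta\ge\eps^{3/2}$, we have $T\le\eps^{-3s_*\log\log\eps^{-1}}$.

Let $v$ be that solution. Its initial value is a trigonometric polynomial, so $u=\tau(v)$ is a smooth solution of \eqref{NLS}. By Proposition \ref{bnf} and Lemma \ref{apriori}, on $[0,T]$,
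\[
\|u\|_{H^s}\le C\kappa^{-1}N^{C_1s}\delta=o(\eps),\qquad\|u-v\|_{L^2}\le\delta^{9/2}.
\]
Every mode of $S$ other than $0$ has modulus at least $K_0>2K$, and $|v_0(0)|=\delta^5$. Hence $\sum_{|j|\le2K}|u_j(0)|^2\le\eps^8$, which covers the modes $|j|\le K$ after the Galilean transformation is undone. Finally,
\[
|u_0(T)|\ge c\,\kappa^{5/2}\delta-\delta^{9/2}\ge\eps^{1+\nu}.
\]
This proves Theorem \ref{main}.\qed

\appendix
\section{Square values of polynomials}

The following elementary lemma replaces a quantitative form of Hilbert's irreducibility theorem. The count of lattice points on a convex arc in its proof is due to Jarn\'ik \cite{Jar}.

\begin{lemma}\label{squares}
Let $\mathcal N$ be large. Consider at most $\mathcal N$ polynomials in $\Z[t_1,\dots,t_9]$, of degree at most two in each variable and with coefficients bounded by $\mathcal N$. There is $t\in\Z^9$ with $|t|\le\mathcal N^C$, $C$ universal, such that each of these polynomials $P$ satisfies:
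\begin{enumerate}
\item[(i)] if $P$ is not constant, then $|P(t)|\ge\mathcal N^2$;
\item[(ii)] if $P(t)$ is a perfect square, then $P\ge0$ on $\R^9$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_j=\mathcal N^{A^j}$, with $A$ a large universal constant. Choose the integers $t_j\in[N_j,2N_j]$ independently and uniformly. A nonzero integer polynomial of degree at most four in each variable, with coefficients bounded by $\mathcal N^3$, is then dominated by its lexicographically leading monomial. So it does not vanish at $t$, and (i) holds.

We show by induction on $j$ that if $P$ depends only on $t_1,\dots,t_j$ and takes a negative value on $\R^j$, then $P(t)$ is a square with probability at most $\mathcal N^{-2}$. A union bound then gives (ii). The case $j=0$ is clear. Write $P=at_j^2+bt_j+c$.

Suppose first that $b^2-4ac$ is the zero polynomial. If $a=0$, then $P=c$ and the induction hypothesis applies. Otherwise $4aP=(2at_j+b)^2$, so $a$ takes a negative value. If $P(t)$ is a square, then so is $a(t)$, since $P(t)\ne0$. We apply the induction hypothesis to $a$.

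Suppose now that $b^2-4ac$ is not the zero polynomial, and fix $t_1,\dots,t_{j-1}$. Then $b^2-4ac\ne0$ and $|a|,|b|,|c|\le N_j^{1/100}$. Hence $|P|\ge N_j/2$ on $[N_j,2N_j]$, and we may assume that $P>0$ there. The second derivative
\[
(\sqrt P)''=\frac{4ac-b^2}{4P^{3/2}}
\]
is nonzero and $O(N_j^{-1.4})$. Three lattice points on the graph of $\sqrt P$ span a triangle of area at least $1/2$. So their abscissae spread over a length at least $N_j^{0.4}$. The probability that $P(t)$ is a square is therefore $O(N_j^{-0.4})\le\mathcal N^{-2}$.
\end{proof}

\end{document}
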